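# Factorials as products of nearby integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Graham asked for the behaviour of f(n), the least spread of a factorization of n! into distinct integers. We prove unconditionally that f(n) = n − (½+o(1)) log₂ n for almost all n. We also prove that the Brocard–Ramanujan equation n!+1 = x², and every equation n! = P(x) with deg P ≥ 2, has O((log N)³) solutions with n ≤ N. The previous bound was about N^{0.97}.

## 1. Results

For n ≥ 3, let f(n) be the least m ≥ 1 for which there are positive integers with

$$n!=a_1\cdots a_t,\qquad a_1<\dots<a_t=a_1+m. \tag{1}$$

Erdős and Graham [EG] asked how f(n) behaves. This is Problem 393 in [Bl]. Trivially f(n) ≤ n−2.

For fixed m, (1) is a finite union of equations n! = P(x) with deg P ≥ 2. The case P(x) = x(x+2) is the problem of Brocard (1876) and Ramanujan (1913). The best previous results known to me are as follows.

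- Berend and Osgood [BO] proved that n! = P(x) is soluble for only o(N) integers n ≤ N.
- Bui, Pratt and Zaharescu [BPZ] improved this to O_P(N^{33/34}), and more precisely obtained the exponent 12√2−16+ε = 0.9705…. This is also the best bound for the Brocard–Ramanujan equation itself.
- These results give f(n) → ∞ on a set of density one, with no stated rate.
- Under the abc conjecture, each equation has finitely many solutions (Luca [Lu]), so f(n) → ∞.

Throughout, log_p is the logarithm to base p, v_p is the p-adic valuation, and s_p is the sum of base-p digits.

**Theorem 1.**

(a) There is an absolute constant C such that f(n) ≥ n − log₂ n − C log log n for all but O(N^{1/3}) integers n ≤ N.

(b) As n → ∞ through a set of density one,
$$f(n)=n-\left(\tfrac12+o(1)\right)\log_2 n .$$

**Theorem 2.** Let P ∈ ℚ[X] have degree d ≥ 2, and put c = 1/(20d²). The number of n ≤ N for which
$$h^dP(x/h)=n!$$
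has a solution in integers x, h with 1 ≤ h ≤ e^{cn} is O_P((log N)³). In particular, n!+1 is a square for only O((log N)³) integers n ≤ N.

Theorem 1 answers the question of Erdős and Graham for almost all n, including the second-order term. I do not prove that f(n) → ∞ along all integers, or that the Brocard–Ramanujan equation has finitely many solutions. Theorems 1(a) and 2 are effective. The proof of Theorem 1(b) is not.

### Method and credit

The proof of Theorem 2 loosely resembles Tao's "anti-sieve" [T]: unusual anatomy forces excess divisibility by small primes, and a second moment shows that this cannot happen often. Here the second moment is taken over pairs of solutions, as in Gallagher's larger sieve [Ga] and the Vandermonde argument of Konyagin and Steger [KS]. For n! = P(x), that inequality is exactly borderline. The excess divisibility at the single prime 2 tips it over.

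I use Tao's method of showing that an interval with prescribed anatomy is short, through the equidistribution of fractional parts {Z/p}. This produces the constant ½.

The matching construction controls digit sums in several bases at once.

- The use of the subspace theorem to study digits follows Drmota–Spiegelhofer [DS] and Li [Li].
- The treatment of large primes is like that in [So] and [Li].
- The use of Marstrand's theorem one scale at a time comes from Peres and Shmerkin [PS].

I recall an abc-conditional proof of f(n) = n − O(log n) in the online discussion of [Bl], and I claim no priority for the elementary Lemma 4.

## 2. Proof of Theorem 2

Suppose first that P = A(X−α)^d. Then n!/A must be the d-th power of a rational number, which Bertrand's postulate excludes for large n.

So assume P has two distinct roots. After clearing denominators and rescaling x, the equation becomes
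$$F(x,h):=\prod_{i=1}^d(x-\alpha_ih)=A\,n!,$$
where F ∈ ℤ[x,h] and A is a nonzero integer.

It suffices to show that, for large M, the window M ≤ n ≤ M + cM/log M contains O(log M) soluble n. Indeed, O(log M) such windows cover [M,2M], and we then sum over dyadic ranges.

Choose one pair (x,h) for each soluble n in the window. Since log n! ≤ log M! + 2cM,
$$\log h\le 2cM,\qquad |x|\ll (M!)^{1/d}e^{cM}.$$

If n < n′ have the same ratio x/h, then n′!/n! is a perfect d-th power. A product of two or more consecutive positive integers is never a perfect power [ES], so n′ = n+1. Keeping only the n of one parity therefore makes the ratios distinct.

Extend v₂ to the algebraic numbers. For each solution choose a root α that maximizes v₂(x−αh), and keep only solutions with the same α.

These two steps lose a factor of at most 2d. Let (x_j,h_j), 1 ≤ j ≤ R, be the remaining pairs. We may assume R > d. For i ≠ j, the integer Δ_{ij} = x_ih_j − x_jh_i is nonzero, and
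$$\log|\Delta_{ij}|\le \tfrac1d\log M!+3cM+O(1). \tag{2}$$

**Divisibility at all primes.** Up to sign, ∏_{i<j} Δ_{ij} is the determinant of the matrix
$$\big(x_j^{\,i}h_j^{\,R-1-i}\big)_{0\le i<R,\ 1\le j\le R}.$$
Write i = qd+r with 0 ≤ r < d. Since F is monic in x, unitriangular row operations replace row i by
$$\big(x_j^{\,r}F(x_j,h_j)^q\,h_j^{\,R-1-i}\big)_j .$$
This row is divisible by (M!)^q. Hence ∏_{i<j} Δ_{ij} is divisible by M! raised to the power
$$\sum_{0\le i<R}\lfloor i/d\rfloor\ \ge\ \frac{R(R-d)}{2d}. \tag{3}$$

**The excess at 2.** Put w = v₂(M!) = M + O(log M), and take a root β ≠ α. For each remaining solution, v₂(x−βh) ≤ v₂(x−αh). Therefore
$$v_2(x-\beta h)\le v_2((\alpha-\beta)h)\le 3cM+O(1).$$
It follows that
$$w\le v_2(F(x,h))\le (d-1)\,v_2(x-\alpha h)+3cM+O(1).$$
Since Δ_{ij} = h_j(x_i−αh_i) − h_i(x_j−αh_j), we obtain
$$v_2(\Delta_{ij})\ge \frac{w}{d-1}-3cM-O(1). \tag{4}$$

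**Conclusion.** Use (3) at the odd primes and (4) at 2. The average of log|Δ_{ij}| over the pairs i < j is then at least
$$\frac{R-d}{d(R-1)}\,(\log M!-w\log2)+\frac{w\log 2}{d-1}-3cM-O(1).$$
Comparison with (2) gives
$$\frac{\log M!}{R-1}\ \ge\ \frac{w\log 2}{d(d-1)}-6cM-O(1)\ \gg\ M .$$
Thus R ≪ log M. ∎

## 3. Factorizations with few factors

**Proposition 3.** Only O(N^{1/3}) integers n ≤ N have a factorization (1) with m ≤ n and 2 ≤ t ≤ 10 log n.

*Proof.* For t = 2, apply Theorem 2 with P = X(X+1) and h = m.

Now let M be large and fix t with 3 ≤ t ≤ 10 log 2M. Suppose that n₁ < … < n_R lie in [M, M+M/log M], are congruent modulo 2t, and each have such a factorization with t factors. Let x_j be the least factor for n_j. Then
$$(n_j!)^{1/t}-n_j\le x_j\le (n_j!)^{1/t},\qquad (n_j!)^{1/t}\ge e^{M/11}.$$
Hence, with an absolute implied constant,
$$x_{j+1}\ge \tfrac12M^2x_j,\qquad \log x_j\le \frac Mt\log M+O(M). \tag{5}$$

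For a prime p, let x_j + b_{j,p} be a factor of largest p-adic valuation in the j-th factorization. Then 0 ≤ b_{j,p} ≤ 2M. The valuation of any other factor is at most that of its difference from this one, and so is at most ⌊log_p 2M⌋. Therefore
$$x_j\equiv-b_{j,p}\pmod{p^{r_p}},\qquad r_p=\max\big(0,\ v_p(M!)-t\lfloor\log_p2M\rfloor\big).$$

Put y = C₀M^{1/t} and D = ∏_{p≤y} p^{r_p}. By Mertens' theorem, once M is large in terms of C₀,
$$\log D\ge\sum_{p\le y}\Big(\frac Mp-1\Big)\log p-\pi(y)\,t\log 2M\ge M\log y-O(M),$$
again with an absolute implied constant. Fix C₀ so large that D > e^M x_R.

Suppose R ≥ 4π(y). The (M+1)^R vectors (c_j) ∈ {0,…,M}^R give at most (2M³+1)^{π(y)} different tuples (Σ_j c_jb_{j,p})_{p≤y}. By the pigeonhole principle, there is a nonzero integer vector with |c_j| ≤ M and
$$\sum_j c_jb_{j,p}=0\qquad\text{for all }p\le y.$$
Then D divides Σ c_jx_j, whose absolute value is at most M²x_R < D. So Σ c_jx_j = 0. This contradicts (5), because the last nonzero term dominates the others.

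Thus the window contains at most 8t·π(C₀M^{1/t}) relevant n for each t. The sum over t ≥ 3 is O(M^{1/3}/log M). Summing over windows proves the proposition. ∎

## 4. The lower bounds in Theorem 1

Take a factorization (1) with m = f(n), and put
$$k=a_1-1,\qquad Y=a_t,\qquad \ell=Y-k,\qquad g=n-\ell\ge1 .$$
Thus f(n) = n−g−1. Call an integer in (k,Y] *omitted* if it is not one of the a_i. The product of the omitted integers is
$$Q=\frac{Y!}{k!\,n!}=\binom Yk\Big/\big((\ell+1)\cdots(\ell+g)\big). \tag{6}$$
Every prime power dividing $\binom Yk$ is at most Y. Hence, for every prime p,
$$v_p(Q)+v_p(g!)\le v_p\binom Yk\le\log_pY. \tag{7}$$

**Lemma 4.** If n is large and t > 10 log n, then Y ≪ n and g ≤ log₂ n + O(log log n).

*Proof.* We have Y ≤ n^{n/t} + n ≤ e^{n/10} + n. By (7), at most log₂Y − ⌊g/2⌋ even integers are omitted. So
$$t\ge\lfloor \ell/2\rfloor+\lfloor g/2\rfloor-\log_2Y\ge n/3.$$
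This gives Y ≤ 2n³, and then (7) gives g ≪ log n.

By (7) again, O(√n log n) omitted integers have a prime factor at most √n. By the upper-bound sieve, O(n/log n) integers of (k,Y] have no such prime factor. Hence t ≥ n − O(n/log n), and so Y ≪ n.

Finally, apply (7) with v₂(g!) = g − O(log 2g). ∎

Proposition 3 and Lemma 4 prove Theorem 1(a).

**Lemma 5.** Fix η > 0. As U → ∞, the fractional parts {Z/p} over the primes U < p ≤ 2U become equidistributed, uniformly for U^{1+η} ≤ Z ≤ U³.

*Proof.* For each fixed integer h ≠ 0, the Vinogradov-type estimate [MRSTT, Proposition 1.12] (see also [T, Theorem 2.5]) gives, in this range,
$$\sum_{U<p\le2U}e^{2\pi ihZ/p}=\int_U^{2U}e^{2\pi ihZ/u}\frac{du}{\log u}+O\Big(\frac U{\log^2U}\Big).$$
Integration by parts bounds the integral by O(U²/Z). Apply Weyl's criterion. ∎

**The lower bound in Theorem 1(b).** By Proposition 3, we may assume that Lemma 4 applies. Fix a small ε > 0. We first show that
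$$k<n^{1/2+2\varepsilon}. \tag{8}$$

Suppose not, and put U = n^{1/2+ε}, so that Y < U². For primes U < p ≤ 2U,
$$v_p\binom Yk=\{k/p\}+\{\ell/p\}-\{Y/p\}\in\{0,1\}.$$
By Lemma 5, this has mean ½+o(1). At most g of these primes divide the denominator in (6). Hence ≫ U/log U of them divide omitted integers.

These omitted integers are distinct because Y < U². They are composite because they exceed k > 2U. But every composite omitted integer has a prime factor at most √Y, so (7) allows only O(√n log n) of them. This contradiction proves (8).

Now let n ∈ [N,2N), and choose b with 2^b ≍ N^{1/2+3ε}. For all but o(N) such n, no multiple of 2^b lies within 3N^{1/2+2ε} of n. By (8), no multiple of 2^b then lies in (ℓ,Y]. So
$$v_2(g!)\le v_2\binom Yk=\sum_{j\ge1}\Big(\Big\lfloor\frac Y{2^j}\Big\rfloor-\Big\lfloor\frac \ell{2^j}\Big\rfloor-\Big\lfloor\frac k{2^j}\Big\rfloor\Big)\le b .$$
Thus g ≤ (½+4ε) log₂ n for almost all n. ∎

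## 5. The upper bound: reduction to a divisibility

For the rest of the paper, fix 0 < ε < 1/10. Let N be a large integer, and put
$$a=\lfloor(\tfrac12-\varepsilon)\log_2N\rfloor,\qquad L=a\log2,\qquad V=\lfloor N^{\varepsilon/2}\rfloor,\qquad g=\lfloor(1-\varepsilon)a\rfloor .$$

**Proposition 6.** For all but o(N) integers n ∈ [N,2N), there is an integer k ∈ [2^aV, 2^{a+1}V) such that
$$Q=\frac{(n+k-g)!}{n!\,k!}$$
is an integer.

Assume this for now, and put Y = n+k−g. Then k ≍ N^{(1−ε)/2}, so 2k² ≤ Y. We show that Q is a product of distinct integers in (k,Y].

As in (6), Q divides $\binom Yk$, so every prime power dividing Q is at most Y. By Lemma 5, some prime q ∈ (k,2k] has {n/q} > 3/4. This prime has a multiple in (n, n+k/2], so it divides Q = (n+1)⋯Y/k!.

Consider the prime powers that exactly divide Q. Use each one exceeding k as a factor by itself. Multiply the others together one at a time, closing a group as soon as its product exceeds k. Each closed group has product at most k².

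This writes Q as a product of pairwise coprime integers in (k,Y], times a leftover r ≤ k coprime to all of them. One of the factors is a power q^j. If r > 1, replace r and q^j by qr and, when j ≥ 2, by q^{j−1} as well. The resulting factors are distinct and lie in (k,Y].

Delete these factors from (k,Y]. The remaining integers have product n!, so
$$f(n)\le Y-k-1=n-g-1\le n-(\tfrac12-2\varepsilon)\log_2n .$$
Letting ε → 0 slowly, here and in §4, proves Theorem 1(b).

It remains to prove Proposition 6. By Legendre's formula,
$$(p-1)\,v_p(Q)=s_p(n)+s_p(k)-s_p(Y)-g. \tag{9}$$
We will make the right side nonnegative for p = 2 by construction. The remaining freedom will be spent on p = 3 and p = 5. For p ≥ 7, typical digits suffice.

## 6. Two lemmas on digits

The *block* of X in base p at positions [j,j′) is ⌊X/p^j⌋ mod p^{j′−j}. Its *size* is H = p^{j′−j}. It records which of H equal subintervals of [0,1) contains {X/p^{j′}}.

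We use the following consequence of the subspace theorem, due to Evertse [Ev, Theorem 2]. Fix a finite set S of primes, an integer r ≥ 1 and κ > 0. Let u′ denote the largest divisor of |u| with no prime factor in S. If u₁,…,u_r are integers with no vanishing nonempty subsum, then
$$|u_1+\dots+u_r|\;u_1'\cdots u_r'\ \gg_{S,r,\kappa}\ \big(\max_i|u_i|\big)^{1-\kappa}. \tag{10}$$

**Lemma 7.** Fix η > 0 and odd primes p₁,…,p_s, not necessarily distinct. Take blocks in base p_i at positions [j_i,j_i′), of sizes H_i, with
$$N^\eta\le p_i^{j_i}<p_i^{j_i'}\le2^a.$$
Assume that any two blocks in the same base p are at least η log_p N positions apart. Let c be an integer, and let w be uniform on W ≥ N^η H₁⋯H_s consecutive integers.

Then the joint distribution of these blocks of c + 2^aw is within o(1) of uniform in total variation. The error is uniform in c, the range of w and the positions.

*Proof.* Put θ_i = 2^a/p_i^{j_i′} ≥ 1 and Z = log N. Write ‖·‖ for the distance to the nearest integer. We claim that every nonzero h ∈ ℤ^s with |h_i| ≤ 2ZH_i satisfies
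$$\|h\cdot\theta\|\ge\omega:=N^{-\eta/2}/(H_1\cdots H_s). \tag{11}$$

First, no nonempty sum of nonzero terms h_iθ_i is an integer. To see this, take a base p occurring in the sum, and let i be its highest block there. Then v_p(h_iθ_i) ≤ log_p(2Z) − j_i. This is negative, and it is smaller than the valuation of every other term.

Let m be the integer nearest to h·θ, and put D = ∏ p_i^{j_i′}. Apply (10), with S = {2,p₁,…,p_s}, to the nonzero numbers among the Dh_iθ_i and −Dm. The largest of their absolute values lies between D·max(1,|m|) and N^{O(1)}. Hence
$$D\,\|h\cdot\theta\|\,\max(1,|m|)\prod_i(2ZH_i)\gg D\max(1,|m|)\,N^{-O(\kappa)}.$$
Taking κ small proves (11).

So the points h·θ with |h_i| ≤ ZH_i are ω-separated modulo 1. Summing over these h,
$$\sum_{h\ne0}\big|\mathbb E\,e^{2\pi i\,w\,h\cdot\theta}\big|\le\sum_{h\neq0}\frac1{2W\|h\cdot\theta\|}\ll\frac{\log N}{W\omega}=o(1).$$

The indicator of an interval of length 1/H_i has a Selberg majorant [Mo, Chapter 1]. This is a trigonometric polynomial of degree at most ZH_i and mean at most (1+1/Z)/H_i. It is nonnegative, so all its Fourier coefficients are bounded by its mean.

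Expanding the product of these majorants shows that every value of the tuple of blocks has probability at most (1+o(1))/(H₁⋯H_s). This implies the lemma. ∎

For the second lemma, let p ∈ {3,5}, and put μ₃ = 1/4 and μ₅ = 5/12. Let σ_J(x) be the sum of the first J base-p digits of {x}, and define
$$\sigma_{J,A}(x)=\max_{|y|\le Ap^{-J}}\sigma_J(x+y).$$
For a finite or infinite binary sequence z, put
$$C(z)=\Big\{\sum_{i\ge1} y_i2^{-i}:\ y_i\in\{0,z_i\}\Big\}.$$
For an integer B ≥ 3, let J = ⌊B log_p 2⌋. With z uniform in {0,1}^B, define
$$G_B(\lambda)=\mathbb E_z\int_0^1\Big(\frac1J\min_{c\in C(z)}\sigma_{J,p+1}(x-\lambda c)-\mu_p\Big)^{+}dx .$$

**Lemma 8.** The function G_B is continuous, and ∫₁^p G_B(λ) dλ → 0 as B → ∞.

*Proof.* Continuity follows from the continuity of translation in L¹(ℝ/ℤ).

Let T be the set of real numbers whose fractional parts have limiting base-p digit frequencies

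- (3/4, 1/4, 0) if p = 3;
- (2/3, 1/4, 1/12, 0, 0) if p = 5.

In each case the mean digit is μ_p. By Eggleston's theorem [Eg], the Hausdorff dimension of T is the entropy of the frequency vector divided by log p. In both cases this exceeds 0.51.

For almost every infinite z, the ones in z have density ½. The mass distribution principle then gives dim C(z) ≥ ½. Hence dim(T×C(z)) ≥ dim T + dim C(z) > 1; see [Fa, Chapters 4 and 7].

Marstrand's theorem [Ma] says that a planar Borel set of dimension greater than 1 has projections of positive length in almost every direction. So T + λC(z) has positive measure for almost every λ. This set is invariant under the dense group ℤ[1/p], so it then has full measure.

Thus, for almost every z, λ and x, there is c ∈ C(z) with τ = x − λc ∈ T. For λ ≤ p, truncating c after B bits changes λc by at most p^{1−J}. The minimum in the definition of G_B, formed with the first B bits of z, is therefore at most σ_{J,2p+1}(τ).

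The digit frequencies of τ exist and none equals 1. So a run of equal digits ending at position J+O(1) has length o(J). A perturbation of size O(p^{−J}) therefore changes only o(J) of the first J digits, and
$$\sigma_{J,2p+1}(\tau)=(\mu_p+o(1))J.$$
Fubini's theorem and dominated convergence finish the proof. ∎

## 7. Deleting binary digits

Put β_p = (p−1)/(2 log p). "With high probability" means with probability 1−o(1).

Suppose a random integer in [0,U) has all point probabilities O(1/U). For fixed p, Chebyshev's inequality shows that with high probability its base-p digit sum is
$$\beta_p\log U+o(\log U). \tag{12}$$

**Proposition 9.** Fix δ > 0 and p₀. Let X be uniform on the integers of [N,2N). For large N, there is an integer-valued function E = E(X) ∈ [0,2^a) with the following properties.

1. Every binary digit 1 of E is also a binary digit 1 of X.
2. The range [N,2N) splits into O(N^{0.999}) intervals, on each of which E is constant.
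3. With probability at least 1−δ, the integer Y = X−E satisfies, for all odd primes p ≤ p₀,
$$s_p(Y)\le\beta_p(\log N+L)-1.444L.$$

*Proof.* **Construction.** Fix a large integer B. Let I₃ be the set of multiples of B in [0.215a+B, a]. Let I₅ be the set of multiples of B in [0.005a+B, 0.215a].

Process the indices i ∈ I₃∪I₅ in decreasing order. For i ∈ I_p, put
$$j=\lfloor i\log_p2\rfloor,\qquad J=\lfloor B\log_p2\rfloor,\qquad\lambda_i=2^i/p^j\in[1,p),$$
and use the following notation:

- z_i is the sequence of bits of X at positions i−1,…,i−B.
- ξ_i is the base-p block of X at positions [j−J,j). These position ranges are disjoint for different i ∈ I_p.
- E_i is the part of E chosen at earlier steps, initially zero.

Put x_i = ξ_i/p^J − E_i/p^j. Choose the least c_i ∈ C(z_i) that minimizes σ_{J,p}(x_i − λ_ic_i), and add 2^ic_i to E. Property 1 is clear.

For p = 3, 5, let Ξ_p be the smallest base-p block of X containing all the ξ_i with i ∈ I_p. Then E is a function of
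$$\mathcal D=(X\bmod 2^a,\ \Xi_3,\ \Xi_5).$$
It uses no digit, in base 2, 3 or 5, whose place value is below 2^{0.005a}/5. Since 2^{0.005a} ≫ N^{0.002}, property 2 follows.

The sizes of Ξ₃ and Ξ₅ have product O(2^a), and N/2^a ≥ N^{2ε}2^a. Conditioning on X mod 2^a and applying Lemma 7 shows that 𝒟 is within o(1) of uniform.

**The controlled digits.** Let i ∈ I_p. The later steps add less than 2^{i−B} to E. So Y/p^j differs modulo 1 from x_i − λ_ic_i by at most p^{1−J}. The sum S_i of the digits of Y at positions [j−J,j) therefore satisfies
$$S_i\le\sigma_{J,p}(x_i-\lambda_ic_i).$$

If 𝒟 were exactly uniform, then z_i, ξ_i and E_i would be independent, with z_i and ξ_i uniform. Adding to x_i an independent uniform element of [0,p^{−J}) would give a uniform point modulo 1, independent of z_i. Consequently
$$\mathbb E\,(S_i/J-\mu_p)^+\le G_B(\lambda_i)+o(1).$$

The number B log_p 2 is irrational, and λ_i = p^{\{i\log_p 2\}}. So, as N → ∞, the average of G_B(λ_i) over i ∈ I_p tends to ∫₀¹ G_B(p^u) du. By Lemma 8, this integral tends to 0 as B → ∞. Also, the positions of Ξ_p that lie in no ξ_i form a proportion at most 1/J.

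By Markov's inequality, we can therefore fix B so that the following holds for large N with probability at least 1−δ/2: for both p = 3 and p = 5, the digits of Y at the positions of Ξ_p have average at most μ_p + 10⁻⁴.

The numbers of these positions are (0.785+o(1))L/log 3 and (0.21+o(1))L/log 5 respectively. Compared with the mean digit (p−1)/2, they save at least γ_pL in the digit sum, where
$$\gamma_3=0.535<\frac{0.785\,(3/4-10^{-4})}{\log3},\qquad \gamma_5=0.206<\frac{0.21\,(19/12-10^{-4})}{\log5}.$$
For p ≥ 7, put γ_p = 0 and regard Ξ_p as empty.

**The other digits.** Fix an odd prime p, and let j₀ = ⌈a log_p 2⌉. The quotient ⌊Y/p^{j₀}⌋ equals either ⌊X/p^{j₀}⌋ or ⌊X/p^{j₀}⌋−1. Estimate (12) applies to both. So with high probability the positions from j₀ upwards contribute β_p(log N − L) + o(L).

For the lower positions outside Ξ_p, fix a small η > 0 and a large integer K. Discard the positions within η log_p N of position 0 or of Ξ_p. Cut the rest into blocks of length K, discarding O(K) further positions.

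By Lemma 7, each such block of X is jointly uniform with 𝒟, up to o(1). Given 𝒟, the corresponding block of Y is obtained from the block of X by subtracting, modulo p^K, a constant and a borrow of 0 or 1. So it takes each value with probability at most 2p^{−K}+o(1). Its digit sum therefore has mean absolute deviation O_p(√K) from (p−1)K/2.

The total deviation, including the discarded positions, has mean O_p((η+K^{−1/2})L) for large N. Since η and K are arbitrary, the total deviation is o(L) with high probability.

**Conclusion.** With probability at least 1−δ, for all odd p ≤ p₀,
$$s_p(Y)\le\beta_p\log N-\gamma_pL+o(L).$$
Now β₃ > 0.910, β₅ > 1.242, and β_p ≥ β₇ > 1.54 for p ≥ 7. Thus β_p + γ_p > 1.445 in every case, which gives property 3. ∎

## 8. Proof of Proposition 6

Put ρ = min(ε/4, 1/2000). Choose p₀ ≥ 5 so that (log p)/(p−1) ≤ ρ/8 for all p > p₀. Fix δ > 0, and take X, E and Y from Proposition 9.

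Let w be uniform on the integers of (V,2V], independent of X. Set
$$k=2^aw-1-E,\qquad n=X+1+g-2^aw .$$
Then Y = n+k−g, and k lies in the required range. The distribution of n is within o(1) of uniform on [N,2N).

Since δ is arbitrary, it suffices to show that, with probability at least 1−δ−o(1), we have v_p(Q) ≥ 0 for every prime p.

**The prime 2.** We have s₂(k) ≥ a − s₂(E). By property 1, s₂(Y) = s₂(X) − s₂(E). By (9) and (12), with high probability,
$$v_2(Q)\ge a-g+s_2(n)-s_2(X)\ge\varepsilon a-o(a)>0 .$$

**Odd primes p ≤ p₀.** Given X, the integer k has the form c + 2^aw. Apply Lemma 7 to one block of fixed length at a time, as in §7. This gives s_p(k) ≥ β_pL − o(L) with high probability. Then (9), (12) and property 3 give
$$(p-1)\,v_p(Q)\ge1.444L-o(L)-g>0,$$
because g ≤ L/log 2 < 1.443L.

For the remaining primes, put u = k−g. Then
$$Q=\frac{\binom Yu}{(u+1)\cdots(u+g)},\qquad v_p\binom Yu=\#\{j\ge1:\ Y\bmod p^j<u\bmod p^j\}. \tag{13}$$
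Given X, the integer u lies in any specified class modulo an odd q with probability at most 1/q + 1/V.

**Primes p₀ < p ≤ L⁴.** Put J_p = ⌊ρ log_p N⌋, so that J_p ≫ L/log L. By property 2 and the independence of w, the pair (Y,u) modulo p^{J_p} is within O(N^{−ρ}) of uniform in total variation.

Under the uniform distribution, at each of the lowest J_p positions, the digit of Y is smaller than that of u with probability at least 1/3. These events are independent, and each one contributes to the count in (13). By Hoeffding's inequality,
$$v_p\binom Yu\ge J_p/4$$
except with probability at most e^{−J_p/72} + O(N^{−ρ}). These error probabilities sum to o(1) over p ≤ L⁴.

The probability that some u+i with 1 ≤ i ≤ g is divisible by a power of p exceeding L⁶ is at most g(L⁻⁶+1/V). These probabilities also sum to o(1). Outside all these events,
$$v_p\big((u+1)\cdots(u+g)\big)\le\frac g{p-1}+6\log_pL\le J_p/4,$$
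by the choice of p₀ and the bound g ≤ log N. So v_p(Q) ≥ 0.

**Primes p > L⁴.** Given X, the product (Y+1)⋯(Y+g) has O(L²) prime factors. Each one exceeding L⁴ divides (u+1)⋯(u+g) with probability O(L⁻³). So with high probability no prime p > L⁴ divides both products.

In that event, suppose p > L⁴ divides (u+1)⋯(u+g). Since p > g, it divides exactly one factor u+i. For every j ≥ 1 with p^j | u+i,
$$u\bmod p^j=p^j-i\ \ge\ p^j-g\ >\ Y\bmod p^j .$$
The last inequality holds because p divides none of Y+1,…,Y+g. By (13), v_p(Q) ≥ 0.

This proves Proposition 6 and completes the proof of Theorem 1. ∎
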